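\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Pz}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\guess}{\mathrm{guess}}

\begin{document}
\title{Proper sample compression schemes need superlinear size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sample compression conjecture predicts that every concept class of VC-dimension $d$ has a compression scheme of size $O(d)$. For ample classes, oriented matroids and complexes of oriented matroids this holds with proper schemes, which reconstruct a concept of the class. We show that the conjecture is false for proper schemes in general. For every constant $C$ and all large $d$ we construct a finite class of VC-dimension at most $d$ that has no proper scheme of size $Cd$, even with labels and side information. The same class has an improper unlabeled scheme of size $d$. The main tool is a family of subspaces, indexed by the vertices of a graph without induced $4$-cycles, whose intersections are large along cliques and trivial along large sparse sets.
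\end{abstract}

\section{Introduction}\label{sec:intro}

Littlestone and Warmuth \cite{LW} observed that many learning algorithms need only a few of their training examples to recover the labels of all the others. Sample compression schemes make this observation into a definition. The basic problem is to determine how few examples suffice for a given class.

Let $U$ be a finite set and let $\C\subseteq\{+,-\}^U$ be a \emph{concept class}. We identify a concept with the set of its positive coordinates. A \emph{sample} is a vector $s\in\{+,-,0\}^U$, and $\underline{s}$ is the set of its non-zero coordinates. We write $s\le s'$ if $s'$ agrees with $s$ on $\underline{s}$. The set of all samples $s$ with $s\le c$ for some $c\in\C$ is denoted by $\RS(\C)$.

\begin{defi}\label{def:scheme}
A labeled sample compression scheme for $\C$, with kernel size $k$ and a finite set $I$ of side information, is a pair of maps
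$$\alpha:\RS(\C)\to\RS(\C)\times I,\qquad \beta:\alpha(\RS(\C))\to\{+,-\}^U,$$
such that whenever $\alpha(s)=(s',\sigma)$ we have $s'\le s$, $|\underline{s'}|\le k$ and $s\le\beta(s',\sigma)$. Its size is $k+\log_2|I|$.
\end{defi}

The scheme is \emph{proper} if all values of $\beta$ lie in $\C$. It is \emph{unlabeled} if $|I|=1$ and $\beta$ depends only on $\underline{s'}$. A lower bound for labeled schemes with side information therefore covers the more restrictive variants as well.

\vspace{7pt}
\noindent
\textit{Example:} Let $\Lambda$ be a set of size $2^d$ and let $U$ consist of all subsets of $\Lambda$. Each $\lambda\in\Lambda$ defines a concept, positive on the subsets that contain $\lambda$. Pick $a\in\Lambda$ at random, split $\Lambda\setminus\{a\}$ randomly into $m$ parts, and label every part by $-$. An improper reconstructor needs no information about this sample, since it may answer $-$ everywhere. A proper one has to find $a$. If even one part is withheld, about $2^d/m$ candidates remain equally likely. So properness is expensive here, but only as expensive as the class is complex: $d$ bits identify $a$, and the VC-dimension is $d$. Our construction stacks many problems of this kind so that their costs add up while their VC-dimensions do not.

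\vspace{7pt}
Recall that $Z\subseteq U$ is \emph{shattered} by $\C$ if every vector of $\{+,-\}^Z$ is the restriction of a concept. The \emph{VC-dimension} $\vc(\C)$ is the largest size of a shattered set. The sample compression conjecture \cite{FW,War} states that schemes of size $O(\vc(\C))$ always exist. Moran and Yehudayoff \cite{MY} obtained size $2^{O(d)}$ for classes of VC-dimension $d$, and Cai et al.\ \cite{Cai} recently lowered this to $O(d^2\log^2d)$. Both schemes are improper. Chernikov \cite{Che} proved that proper schemes of size $2^{O(d)}$ exist for every class.

For structured classes, proper schemes of the conjectured size are common. Size $d$ is achieved for maximum classes \cite{FW,CCMW}, ample classes \cite{MW} and the topes of complexes of oriented matroids \cite{CKP}. Marc \cite{Marc} obtained proper unlabeled schemes of size $d$ for the topes of oriented matroids. Nearly linear proper schemes are known for balls in graphs of bounded treewidth \cite{BHMR}. In the other direction, $d$ examples can be necessary \cite{FW}, and unlabeled schemes can need more than $d$ \cite{PT}. To our knowledge, no superlinear lower bound was known for general schemes, proper or not.

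In this paper we prove such a bound for proper schemes: the worst-case size of an optimal proper scheme, divided by the VC-dimension, tends to infinity (Theorem \ref{thm:main}). The results above on proper schemes thus cannot be extended to all classes, even at the loss of a constant factor. Our classes have improper unlabeled schemes of size $d$ (Corollary \ref{cor:closed}), so they separate the two notions. They do not settle the conjecture for improper schemes.

\section{Preliminary definitions and first results}\label{sec:prelim}

\subsection{Puzzles}

\noindent
\textbf{Puzzles:} All the samples in our lower bound are entirely negative and are realized by a single concept. It is convenient to describe an element of $U$ by the set of concepts that it rules out. We write $[m]=\{1,\dots,m\}$.

\begin{defi}
A \emph{puzzle} $\Pz$ of length $m\ge0$ consists of a finite set $\Lambda$ of \emph{candidates}, a finite set $U=U_1\sqcup\dots\sqcup U_m$ of \emph{elements}, a \emph{hole} $H_u\subseteq\Lambda$ for each $u\in U$, and a random tuple $y\in U_1\times\dots\times U_m$. The values that $y$ takes with positive probability are the \emph{instances}. For every instance $y$ we require that exactly one candidate lies outside $H_{y_1}\cup\dots\cup H_{y_m}$. It is called the \emph{solution} $a(y)$.
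\end{defi}

The elements of $U_t$ are said to have \emph{color} $t$. The class $\C(\Pz)$ consists of the concepts $\{u\in U\mid \lambda\in H_u\}$ for $\lambda\in\Lambda$.

\vspace{7pt}
\noindent
\textbf{Breadth, overlap and hardness:} A set $Z\subseteq U$ is \emph{intersecting} if some candidate lies in the holes of all its elements. A \emph{witness} for $u\in Z$ is a candidate that lies in the holes of all elements of $Z\setminus\{u\}$ but not in $H_u$. We call $Z$ \emph{irredundant} if it is intersecting and each of its elements has a witness. We use three parameters.
\begin{itemize}
\item The \emph{breadth} $\br(\Pz)$ is the largest size of an irredundant set.
\item The \emph{overlap} $\ov(\Pz)$ is the largest size of an intersecting set in which every two elements occur together in some instance.
\item For $K\subseteq[m]$ put $y_K=(y_t)_{t\in K}$, and let $\guess(\Pz,K)$ be the maximum of $\Pr[f(y_K)=a(y)]$ over all functions $f$. The puzzle is \emph{$(h,b)$-hard} if
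$$\guess(\Pz,K)\le 2^{-b(h-|K|)}\qquad\text{for all }K\subseteq[m].$$
\end{itemize}
Informally, in an $(h,b)$-hard puzzle each element short of $h$ costs $b$ bits of information about the solution.

\begin{lem}\label{lem:puzzle}
Let $\Pz$ be an $(h,b)$-hard puzzle of length $m$, where $b\geq 0$. Then $\vc(\C(\Pz))\le\br(\Pz)$, and every proper scheme for $\C(\Pz)$ with kernel size $k$ satisfies
$$\log_2|I|\ge b(h-k)-m.$$
\end{lem}
\begin{proof}
A shattered set is irredundant, which gives the first assertion.

Fix a proper scheme. For $K\subseteq[m]$ with $|K|\le k$ and $\sigma\in I$, define $f_{K,\sigma}(y_K)$ as follows. Label the entries of $y_K$ by $-$, apply $\beta$ with side information $\sigma$, and take a candidate that defines the resulting concept. If $\beta$ is undefined there, take any candidate. For an instance $y$, the sample that labels $y_1,\dots,y_m$ by $-$ is realizable, and $a(y)$ is the only candidate whose concept realizes it. Hence $f_{K,\sigma}(y_K)=a(y)$ for at least one pair $(K,\sigma)$. The union bound gives $1\le 2^m\,|I|\,2^{-b(h-k)}$.
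\end{proof}

\subsection{Lifts without induced $4$-cycles}

We shall replace each element of a puzzle by many copies, so that the copies in a large intersecting set rarely occur together. The copies will be cosets in a finite group.

\vspace{7pt}
\noindent
\textbf{Groups:} Finite groups with the property below were constructed by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} and by Otto \cite{Otto}, and were brought into learning theory in \cite{BCDMY}. We include a proof, which is Otto's amalgamation argument specialized to cycles of length four.

\begin{lem}\label{lem:group}
For every finite set $\Sigma$ there is a finite group $G$ generated by involutions indexed by $\Sigma$, with the following properties. Here $G_A$ is the subgroup generated by $A\subseteq\Sigma$.
\begin{enumerate}[(a)]
\item There is a homomorphism $G\to\F_2^\Sigma$ that maps the generators to the standard basis.
\item Let $X_1,X_2,X_3,X_4$ be left cosets of subgroups of the form $G_A$. If $X_i\cap X_{i+1}\ne\emptyset$ for all $i$ modulo $4$, then $X_1\cap X_3\neq\emptyset$ or $X_2\cap X_4\neq\emptyset$.
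\end{enumerate}
\end{lem}
\begin{proof}
We define finite groups $G_A$, generated by involutions indexed by $A$, by induction on $|A|$. We maintain that for $J\subseteq A$:
\begin{enumerate}[(i)]
\item a word over $J$ is trivial in $G_A$ if and only if it is trivial in $G_J$, so that $G_J$ is a subgroup of $G_A$;
\item deleting the letters outside $J$ defines a homomorphism $G_A\to G_J$.
\end{enumerate}
Applying (ii) to an element of $G_J\cap G_{J'}$ shows that $G_J\cap G_{J'}=G_{J\cap J'}$ inside $G_A$.

For $|A|\le 1$ let $G_A=\Z_2^A$. Once $G_B$ and $G_C$ are defined, let the \emph{amalgam} $M(B,C)$ be the disjoint union of the sets $G_B$ and $G_C$, with the two copies of $G_{B\cap C}$ identified. The letters of $B$ act on the part $G_B$ by right multiplication, and so do the letters of $C$ on the part $G_C$. A letter fixes every point on which its action has not been specified. Thus every letter acts as a permutation of order at most two. If $C\subseteq B$, then $M(B,C)$ is simply $G_B$.

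For $|A|\ge2$ let $G_A$ be the permutation group that the letters of $A$ generate on the disjoint union of all $M(B,C)$ with $B,C\subsetneq A$. Let $J\subsetneq A$. The action on $M(J,\emptyset)=G_J$ gives (ii) and the ``only if'' part of (i).

For the converse, consider the orbits of the letters of $J$ on $M(B,C)$. A coset of $G_{J\cap B}$ in $G_B$ either misses the common part $G_{B\cap C}$, or meets it in a single coset $gG_{J\cap B\cap C}$ with $g\in G_{B\cap C}$. The same holds for the cosets of $G_{J\cap C}$ in $G_C$. So each orbit is a single coset, or a union $gG_{J\cap B}\cup gG_{J\cap C}$ glued along $gG_{J\cap B\cap C}$. In both cases it is isomorphic to an amalgam $M(B',C')$ with $B',C'\subseteq J$. The group $G_J$ acts on each such amalgam: by its definition if $B',C'\subsetneq J$, and because the amalgam equals $G_J$ otherwise. Hence a word over $J$ that is trivial in $G_J$ acts trivially on $M(B,C)$. This proves (i).

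Put $G=G_\Sigma$. Property (a) follows from (ii) applied to singletons. For (b), translate the cosets so that $X_2=G_B$ and $X_3=G_C$. Then $X_1=bG_A$ and $X_4=cG_D$ for some $b\in G_B$, $c\in G_C$ and $A,D\subseteq\Sigma$. Since $X_1$ meets $X_4$, we have $bg=cg'$ for some $g\in G_A$ and $g'\in G_D$. The group $G$ acts on $M(B,C)$. Applying both sides of this equation to the point $1$ of the common part, we see that the $A$-orbit of the point $b$ meets the $D$-orbit of the point $c$.

If $X_1\cap X_3=\emptyset$, then $bG_{A\cap B}$ misses the common part, so the first orbit lies in $G_B\setminus G_{B\cap C}$. If $X_2\cap X_4=\emptyset$, the second orbit lies in $G_C\setminus G_{B\cap C}$ for the same reason. These two sets are disjoint, so the two conditions cannot both hold.
\end{proof}

\noindent
\textbf{Lifts:} We now apply the groups to puzzles.

\begin{lem}\label{lem:lift}
For every puzzle $\Pz$ there are a puzzle $\widetilde\Pz$ of the same length and with the same candidates, and a graph $\Gamma$ on the elements of $\widetilde\Pz$, such that:
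\begin{enumerate}[(a)]
\item $\br(\widetilde\Pz)\le\br(\Pz)$, and $\guess(\widetilde\Pz,K)\le\guess(\Pz,K)$ for all $K$;
\item every instance of $\widetilde\Pz$ is a clique of $\Gamma$;
\item $\Gamma$ has no induced $4$-cycle;
\item every intersecting clique of $\Gamma$ has at most $\ov(\Pz)$ elements.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Y$ be the set of instances of $\Pz$, and let $\Sigma$ be the set of unordered pairs of distinct instances. Take $G$ from Lemma \ref{lem:group}. By part (a) of that lemma there is a homomorphism $\partial:G\to\F_2^{\Y}$ that sends the generator $\{y,y'\}$ to $e_y+e_{y'}$. Fix $y^0\in\Y$, and for $y\in\Y$ let
$$\Omega_y=\{g\in G\mid \partial g=e_y+e_{y^0}\}.$$
These sets are non-empty, and right multiplication by the generator $\{y,y'\}$ is a bijection from $\Omega_y$ to $\Omega_{y'}$. For an element $u$ of $\Pz$, let $\Sigma_u$ consist of the pairs of instances that both contain $u$.

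To draw an instance $\tilde y$ of $\widetilde\Pz$, draw $y$ as in $\Pz$, draw $g\in\Omega_y$ uniformly, and put
$$\tilde y_t=(y_t,\;gG_{\Sigma_{y_t}})\qquad\text{for every color }t.$$
The elements of $\widetilde\Pz$ are all the pairs $(u,X)$ that arise in this way. Such a pair inherits the color and the hole of $u$, so $a(\tilde y)=a(y)$. Two distinct elements are adjacent in $\Gamma$ if their cosets meet. Then (b) is clear, and (c) follows from Lemma \ref{lem:group}(b).

The elements of an irredundant set have distinct holes, so such a set projects injectively to an irredundant set of $\Pz$. Next suppose that $y\neq y'$ and $y_K=y'_K$. The generator $\{y,y'\}$ lies in $\Sigma_{y_t}$ for all $t\in K$, so the bijection $\Omega_y\to\Omega_{y'}$ preserves $\tilde y_K$. Hence the law of $\tilde y_K$ given $y$ depends only on $y_K$. A guess based on $\tilde y_K$ is therefore a randomized guess based on $y_K$. This proves (a).

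Finally, let $(u,X)$ be an element and let $g\in X$. The vector $\partial g+e_{y^0}$ has odd weight and is supported on instances that contain $u$. Indeed, this holds for the element of $\Omega_y$ that defined $X$, and it is preserved by the generators in $\Sigma_u$. So if $(u,X)$ and $(u',X')$ are adjacent, some instance of $\Pz$ contains both $u$ and $u'$. Moreover $u\ne u'$, since distinct cosets of one subgroup are disjoint. This gives (d).
\end{proof}

The following is a qualitative form of a theorem of Gy\'arf\'as, Hubenko and Solymosi \cite{GHS}.

\begin{claim}\label{clm:sparse}
For every $0<\varepsilon<1$ there is $\gamma>0$ such that a graph on $s$ vertices, with no induced $4$-cycle and no clique of more than $\gamma s$ vertices, has at most $\varepsilon s^2$ edges.
\end{claim}
\begin{proof}
Put $t=\lceil2/\varepsilon\rceil$ and $\gamma=\varepsilon/t^2$. The common neighbors of two non-adjacent vertices form a clique, so there are at most $\gamma s$ of them. Call a vertex \emph{heavy} if its degree is at least $\varepsilon s$. The neighborhoods of $t$ pairwise non-adjacent heavy vertices would cover at least $t\varepsilon s-\binom t2\gamma s>s$ vertices. So a largest independent set $A$ of heavy vertices has fewer than $t$ elements.

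Every other heavy vertex has a neighbor in $A$. At most $\binom t2\gamma s$ vertices have two or more. For $v\in A$, the heavy vertices whose only neighbor in $A$ is $v$ form a clique together with $v$, since otherwise two of them could replace $v$. Hence there are at most $t^2\gamma s=\varepsilon s$ heavy vertices, and the degrees sum to at most $2\varepsilon s^2$.
\end{proof}

\subsection{Subspaces and linear maps}

\noindent
\textbf{Commuting and free subspaces:} Consider subspaces that each have codimension a $1/n$ fraction of the ambient dimension. If their projections commute and are independent, $rn$ of them still share roughly an $e^{-r}$ fraction of the space. If they are in general position, $n$ of them already share nothing. The next lemma obtains both behaviors in one family. This contrast is familiar from the quantum Lov\'asz local lemma \cite{HLSZ} and from mixtures of classical and free independence \cite{SW}.

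We use two classical facts. First, a free product of finitely many finite groups is residually finite \cite{Gru}. For the second, a partition of $[\ell]$ is \emph{crossing} if there are $i_1<i_2<i_3<i_4$ with $i_1,i_3$ in one block and $i_2,i_4$ in another. The free Poisson law $\mu$ of rate $2$ is a probability measure supported on $[3-2\sqrt2,\,3+2\sqrt2]\subseteq[1/6,6]$, and
\begin{equation}\label{eq:moments}
\int x^\ell\,d\mu(x)=\sum_{\pi\text{ non-crossing}}2^{|\pi|},
\end{equation}
where $\pi$ ranges over partitions of $[\ell]$ and $|\pi|$ is the number of blocks \cite[Lecture 12]{NS}.

\begin{lem}\label{lem:subspaces}
For every $0<\eta<1$ there is $0<\gamma(\eta)\le 1/2$ with the following property. Let $n\ge1/\gamma(\eta)$ be an integer and let $\Gamma$ be a finite graph with no induced $4$-cycle. Then there is a multiple $N$ of $n$ such that, for every sufficiently large prime $q$, there are an $\F_q$-vector space $W$ of dimension at most $N$ and subspaces $W_v\subseteq W$, one for each vertex $v$, satisfying:
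\begin{enumerate}[(a)]
\item $\dim\bigcap_{v\in Q}W_v\ge\big((1-1/n)^{|Q|}-\eta\big)N$ for every clique $Q$, where the empty intersection is $W$;
\item $\bigcap_{v\in Z}W_v=0$ for every set $Z$ of $2n$ vertices that contains no clique of more than $\gamma(\eta)n$ vertices.
\end{enumerate}
\end{lem}
\begin{proof}
Fix an even $L\ge 2$ with $(35/36)^L\le\eta/2$. For each non-empty independent set $Y$ of $\Gamma$, take the free product of copies of $\Z_n$ indexed by $Y$. Choose a finite quotient $G_Y$ of it in which every non-trivial product of at most $L$ powers of generators remains non-trivial. In particular $G_{\{v\}}=\Z_n$. Let $G=\Z_n\times\prod_YG_Y$ and $N=|G|$. For a vertex $v$, let $g_v\in G$ equal the generator indexed by $v$ in every factor $G_Y$ with $v\in Y$, and $1$ in all other factors. Then $g_v$ has order $n$. If $v$ and $v'$ are adjacent, then $g_v$ and $g_{v'}$ commute, since no $Y$ contains both.

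In the real regular representation of $G$, the matrices $P_v=\frac1n\sum_{i\in\Z_n}g_v^i$ are orthogonal projections. Let $\tau$ be the trace divided by $N$. For vertices $v_1,\dots,v_\ell$ we have
$$\tau(P_{v_1}\cdots P_{v_\ell})=\Pr\big[g_{v_1}^{i_1}\cdots g_{v_\ell}^{i_\ell}=1\big],$$
where the exponents are independent and uniform in $\Z_n$. Let $\pi$ be the partition of $[\ell]$ into classes of equal vertices. Call a subset of $[\ell]$ \emph{balanced} if its exponents sum to zero. We make three observations.
\begin{enumerate}[(i)]
\item The probability is always at most $n^{-|\pi|}$. Indeed, the factors $G_{\{v\}}$ show that the product is trivial only if all blocks of $\pi$ are balanced.
\item If $\pi$ is non-crossing, the probability equals $n^{-|\pi|}$. Such a partition has a block that is an interval, and removing these intervals one by one shows that the product is trivial whenever all blocks are balanced.
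\item If $\pi$ is crossing, $\ell\le L$, and no two of the vertices are adjacent, the probability is $O_L(n^{-|\pi|-1})$. Here a trivial product is trivial in the free product on $Y=\{v_1,\dots,v_\ell\}$. So some maximal run of equal vertices is balanced, as otherwise the word would be reduced and non-empty. Remove this run and repeat. The removed sets form a non-crossing refinement of $\pi$ with balanced blocks. It has more than $|\pi|$ blocks, and there are $O_L(1)$ possible refinements.
\end{enumerate}

If $Q$ is a clique, then $\prod_{v\in Q}(1-P_v)$ is the projection onto the common kernel of the $P_v$, $v\in Q$. Expanding the product and using (ii), we find that this kernel has dimension $(1-1/n)^{|Q|}N$.

Now let $Z$ be a set of $2n$ vertices spanning at most $\varepsilon(2n)^2$ edges, and put $A=\sum_{v\in Z}P_v$. For $\ell\le L$, expand $\tau(A^\ell)$ and group the sequences of vertices by their partition $\pi$. By (ii), a non-crossing $\pi$ contributes $2^{|\pi|}+O_L(1/n)$. For a crossing $\pi$, at most $\ell^2\varepsilon(2n)^{|\pi|}$ sequences contain two adjacent vertices, so by (i) and (iii) it contributes $O_L(\varepsilon+1/n)$. Thus $\tau(A^\ell)$ differs from \eqref{eq:moments} by $O_L(\varepsilon+1/n)$. The polynomial $\varphi(x)=(1-x/6)^L$ is non-negative and $\varphi(0)=1$. Therefore
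$$\frac{\dim\ker A}{N}\le\tau(\varphi(A))\le\int\varphi\,d\mu+O_L(\varepsilon+1/n)\le\frac\eta2+O_L(\varepsilon+1/n).$$
Choose $\varepsilon\le 1/2$, depending only on $\eta$, so that the right side is at most $\eta$ for all $n\ge1/\varepsilon$. By Claim \ref{clm:sparse} we can then choose $\gamma(\eta)\le\varepsilon$ so that every $Z$ in (b) spans at most $\varepsilon(2n)^2$ edges. Since the $P_v$ are positive semidefinite, their common kernel over $v\in Z$ is $\ker A$, and it has dimension at most $\lfloor\eta N\rfloor$.

There are finitely many such kernels, so a generic integer matrix $B$ with $\lfloor\eta N\rfloor$ rows and $N$ columns is injective on all of them. Reduce the integer matrices $B$ and $nP_v$ modulo $q$, and put $W=\ker B$ and $W_v=W\cap\ker(nP_v)$. For large $q$, the reduction preserves the ranks of the finitely many matrices obtained by stacking some of these. This gives (b). It also gives (a), since $B$ imposes at most $\eta N$ equations.
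\end{proof}

\noindent
\textbf{Triangular systems of equations:} The last ingredient is a triangular variant of the standard fact that random linear codes can be list-decoded from erasures \cite{Gur}. What matters is that $s$ does not depend on $E$.

\begin{lem}\label{lem:maps}
Let $n,\nu\ge1$, let $W$ be an $\F_q$-vector space of dimension at most $n\nu$, and let $\T$ be a non-empty finite set. There is an integer $s$ such that for every $E\ge1$ there are linear maps
$$\Phi_{j,\theta}:W^{j-1}\to\F_q^\nu\qquad(j\in[E],\ \theta\in\T)$$
with the following property. Let $J\subseteq[E]$ and $i\in[E]$, and let $S$ be a set of at least $2n|J|+E$ pairs $(j,\theta)$ with $j>i$. Then the vectors $w\in W^E$ that satisfy
$$w_j=0\ \text{ for } j\notin J,\qquad \Phi_{j,\theta}(w_1,\dots,w_{j-1})=0\ \text{ for }(j,\theta)\in S,$$
have at most $q^s$ distinct prefixes $(w_1,\dots,w_i)$.
\end{lem}
\begin{proof}
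Choose $s$ with $q^{s\nu/2}\ge12|\T|$, and choose the maps independently and uniformly. Fix $J$ and $i$, and put $t=2n|J|+E$. It suffices to consider sets $S$ of size exactly $t$. Since $t\ge E$, there are at most $\binom{|\T|E}{t}\le(3|\T|)^t$ of them.

If the property fails for $S$, there are $s$ solutions whose prefixes of length $i$ are linearly independent. There are at most $q^{sn\nu|J|}\le q^{s\nu t/2}$ choices of $s$ vectors supported on $J$. For a fixed choice with independent prefixes, each map indexed by $S$ vanishes on all of them with probability $q^{-s\nu}$. So the property fails for $(J,i)$ with probability at most
$$\big(3|\T|\,q^{-s\nu/2}\big)^t\le4^{-E}.$$
There are $2^EE<4^E$ pairs $(J,i)$, so a suitable choice of maps exists.
\end{proof}

\section{Main result}\label{sec:res}

We can now state the lower bound.

\begin{thm}\label{thm:main}
For every positive integer $C$ and every sufficiently large $d$ there is a finite concept class $\C$ with $\vc(\C)\le d$, such that every proper labeled sample compression scheme for $\C$ with kernel size at most $Cd$ uses more than $Cd$ bits of side information. In particular, classes of VC-dimension $d$ do not always have proper schemes of size $O(d)$.
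\end{thm}

The theorem is a consequence of Lemma \ref{lem:puzzle} and Proposition \ref{prop:iterate} below. Put $r=12C$ and $R=r4^{r+2}$. For large $d$, the proposition provides an integer $n$ with $5n\le d\le6n$, and an $(rn,R)$-hard puzzle $\Pz$ of length $Rn$ and breadth at most $5n$. Then $\vc(\C(\Pz))\le d$. A proper scheme with kernel size at most $Cd\le rn/2$ satisfies
$$\log_2|I|\ge Rrn/2-Rn\ge5Rn>Cd,$$
as claimed.

The puzzle is built by repeating one step, Proposition \ref{prop:step}, whose idea is as follows. We add an unknown vector $w\in W$ to the solution, and we cut the hole of every old element down to a coset of the subspace that Lemma \ref{lem:subspaces} assigns to it. Even $rn$ elements of one instance leave a constant fraction of $w$ undetermined, so further elements are needed to find it. On the other hand, any $2n$ intersecting elements determine $w$. A large irredundant set therefore cannot exploit the old puzzle and the new vector at the same time. New elements that locate $w$ are added as in the example of Section \ref{sec:intro}. On their own they would have huge breadth, so we take many independent copies and tie them together by the equations of Lemma \ref{lem:maps}.

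\begin{prop}\label{prop:step}
Let $r,b\ge1$ be integers, $\delta=4^{-(r+2)}$ and $\gamma=\gamma(\delta)$. Let $n\ge1/\gamma$ be an integer, and let $\Pz$ be an $(h,b)$-hard puzzle of length $m$ with $h\le rn$ and $\ov(\Pz)\le\gamma n$. Then for every sufficiently large $E$ there is a puzzle $\Pz'$ of length $E(m+n)$ such that:
\begin{enumerate}[(a)]
\item $\ov(\Pz')\le E(\ov(\Pz)+1)$;
\item $\br(\Pz')\le E(\max\{\br(\Pz),4n\}+2)$;
\item $\Pz'$ is $(E(h+\delta n),b)$-hard.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\widetilde\Pz$ and $\Gamma$ from Lemma \ref{lem:lift}, and let $\Lambda$ be the set of candidates. Apply Lemma \ref{lem:subspaces} to $\Gamma$ with $\eta=\delta$. We obtain $N$, $W$ and the subspaces $W_u$, where we choose $q$ so large that
\begin{equation}\label{eq:q}
q\ge2^b\qquad\text{and}\qquad q^{\delta N}\ge n.
\end{equation}
By Lemma \ref{lem:lift}(d), an intersecting set contains no clique of more than $\gamma n$ elements. Hence
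\begin{equation}\label{eq:pin}
\bigcap_{u\in Z}W_u=0\quad\text{for every intersecting set $Z$ of at least $2n$ elements of }\widetilde\Pz.
\end{equation}
Let $\nu=N/n$, and let $\T$ be the set of pairs $(t,T)$ with $t\in[n]$ and $T\subseteq W$. Take $s$ from Lemma \ref{lem:maps}. Let $E\ge|\T|+q^s$, and take the maps $\Phi_{j,t,T}$ from the same lemma.

The candidates of $\Pz'$ are the pairs $(\lambda,w)\in\Lambda^E\times W^E$. Its elements are divided into \emph{blocks} $j\in[E]$, and are of two kinds.
\begin{enumerate}[(i)]
\item An \emph{old} element is a triple $(j,u,A)$, where $u$ is an element of $\widetilde\Pz$ and $A$ is a coset of $W_u$ in $W$. Its color is $(j,t)$, where $t\in[m]$ is the color of $u$. Its hole is
$$\{(\lambda,w)\mid \lambda_j\in H_u,\ w_j\in A\}.$$
\item A \emph{new} element is a quadruple $(j,t,T,v)$ with $(t,T)\in\T$ and $v\in\F_q^\nu$. Its color is $(j,m+t)$. Its hole is
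$$\{(\lambda,w)\mid w_j\in T,\ \Phi_{j,t,T}(w_1,\dots,w_{j-1})=v\}.$$
\end{enumerate}
An instance is drawn as follows, with all choices independent. For each $j$ draw an instance $\tilde y^j$ of $\widetilde\Pz$ and a uniform vector $w_j\in W$. Put each vector of $W\setminus\{w_j\}$ into one of $n$ \emph{tiles} $T_{j,1},\dots,T_{j,n}$, uniformly at random. The instance consists of the old elements $(j,u,w_j+W_u)$ for $u$ in $\tilde y^j$, and the new elements
$$\big(j,\,t,\,T_{j,t},\,\Phi_{j,t,T_{j,t}}(w_1,\dots,w_{j-1})\big),\qquad t\in[n].$$

Put $\lambda_j=a(\tilde y^j)$. The candidate $(\lambda,w)$ lies in no hole of the instance. Let $(\lambda',w')$ be any other candidate. If $w'\ne w$, let $j$ be the first index with $w'_j\ne w_j$. Then $w'_j$ lies in a tile of block $j$, and $(\lambda',w')$ lies in the hole of the corresponding new element. If $w'=w$, then $\lambda'_j\ne\lambda_j$ for some $j$, and $(\lambda',w')$ lies in the hole of an old element of block $j$. So $\Pz'$ is a puzzle, and $(\lambda,w)$ is the solution. We now verify the three properties.

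\vspace{5pt}
\noindent
(a) \emph{Overlap.} Let $Z$ be an intersecting set whose elements pairwise occur together in instances. Two new elements of one block that occur together have disjoint tiles, so $Z$ contains at most one new element of each block. The old elements of $Z$ in one block correspond bijectively to an intersecting clique of $\Gamma$. So there are at most $\ov(\Pz)$ of them.

\vspace{5pt}
\noindent
(b) \emph{Breadth.} Let $Z$ be irredundant, and let $(\lambda^*,w^*)$ lie in the holes of all its elements. The coset $A$ of an old element of $Z$ and the value $v$ of a new one are determined by the remaining data and $w^*$. So the set $Z_j$ of old elements of $Z$ in block $j$ corresponds bijectively to an intersecting set of $\widetilde\Pz$. Likewise, the new elements of $Z$ have distinct indices $(j,t,T)$. Let
$$J=\{j\in[E]\mid |Z_j|\le2n\}.$$

Consider $j\notin J$, and let $(\lambda,w)$ be a witness for any element of $Z$. It lies in the holes of at least $2n$ elements of $Z_j$, so \eqref{eq:pin} gives
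\begin{equation}\label{eq:fixed}
w_j=w^*_j\qquad\text{for all }j\notin J.
\end{equation}
In particular, a witness for $(j,u,A)\in Z_j$ has $w_j\in A$. It must therefore have $\lambda_j\notin H_u$, while $\lambda_j$ lies in the holes of the other elements of $\widetilde\Pz$ that appear in $Z_j$. Hence $Z_j$ corresponds to an irredundant set of $\widetilde\Pz$, and $|Z_j|\le\br(\Pz)$ for $j\notin J$.

We claim that $Z$ has at most $2n|J|+2E$ new elements. Suppose it has at least $p=2n|J|+E$ of them. Let $i\ge0$ be the largest integer such that at least $p$ of them lie in blocks $j>i$, and let $S$ be the set of indices of the new elements of $Z$ in these blocks. Then $p\le|S|<p+|\T|$.

Let $(\lambda,w)$ be a witness for a new element in a block $j\le i$. By \eqref{eq:fixed}, the vector $w-w^*$ is supported on $J$. The witness lies in the holes of the elements indexed by $S$, so the corresponding maps vanish on $w-w^*$. By Lemma \ref{lem:maps}, there are at most $q^s$ possibilities for $(w_1,\dots,w_i)$. This prefix decides membership in the hole of every new element of the first $i$ blocks. Witnesses for different such elements thus have different prefixes, and $Z$ has at most $q^s$ new elements in these blocks. The claim follows because $|\T|+q^s\le E$. Altogether,
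$$|Z|\le(E-|J|)\,\br(\Pz)+2n|J|+(2n|J|+2E)\le E\big(\max\{\br(\Pz),4n\}+2\big).$$

\vspace{5pt}
\noindent
(c) \emph{Hardness.} Fix a set $K$ of colors of $\Pz'$ and a function that guesses the solution from the elements with these colors. Let $K_j\subseteq[m]$ be the set of old colors that $K$ contains in block $j$, and let $\ell$ be the number of new colors in $K$. Call block $j$ \emph{light} if $|K_j|\le(r+1)n$, and let $L$ be the number of light blocks. Call a light block \emph{open} if $K$ misses at least one of its new colors. There are at least $L-\ell/n$ open blocks.

We first bound the probability of guessing $w$, conditioned on $F=(\tilde y^j_{K_j})_{j\in[E]}$. Let $V_j$ be the intersection of the subspaces $W_u$ over the entries $u$ of $\tilde y^j_{K_j}$. These entries form a clique, and $(1-1/n)^n\ge1/4$ as $n\ge2$. So for a light block, Lemma \ref{lem:subspaces}(a) gives
\begin{equation}\label{eq:residual}
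\dim V_j\ge(4^{-(r+1)}-\delta)N=3\delta N.
\end{equation}
Condition also on $w_j$ and on all tiles in every block that is not open. What remains to be observed is the coset $w_j+V_j$ and the visible tiles in each open block, together with $\ell$ values in $\F_q^\nu$.

For an open block $j$, let $Q_j$ be the law that its visible tiles would have if \emph{every} vector of $W$ were put into a random tile. In that experiment a given vector lands in an invisible tile with probability at least $1/n$. Hence, given $w_j$, each possible value of the visible tiles has probability at most $n$ times its $Q_j$-probability. So for a fixed observation, the probability that it occurs and that $w$ is guessed correctly is at most
$$\prod_{j\text{ open}}\frac{n}{|W|}\,Q_j(\text{the observed tiles of block } j).$$
We sum this over all observations. There are $|W|/|V_j|$ cosets in block $j$ and $q^{\nu\ell}$ tuples of values, and each $Q_j$ sums to one. Using \eqref{eq:q}, \eqref{eq:residual} and $N=n\nu$, we find that $w$ is guessed with probability at most
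$$q^{\nu\ell}\prod_{j\text{ open}}\frac n{|V_j|}\le q^{\nu\ell-2\delta N(L-\ell/n)}\le q^{-2\nu(\delta nL-\ell)}.$$
Since $q\ge 2^b$ and a probability is at most one, this yields the bound
\begin{equation}\label{eq:w}
\Pr[w\text{ is guessed}\mid F]\le2^{-b(\delta nL-\ell)}.
\end{equation}

Given $F$, the tuple $\lambda$ is independent of $w$ and of the tiles. The guess is a function of $F$, $w$ and the tiles. So the conditional probability of guessing $(\lambda,w)$ is at most the bound \eqref{eq:w} multiplied by $\max_{\lambda'}\Pr[\lambda=\lambda'\mid F]$. The blocks are independent, so the expectation of this maximum is $\prod_j\guess(\widetilde\Pz,K_j)$.

For a light block we use $\guess(\widetilde\Pz,K_j)\le2^{-b(h-|K_j|)}$, which holds by Lemma \ref{lem:lift}(a). Any other block has $|K_j|>(r+1)n\ge h+\delta n$, and hence $\guess(\widetilde\Pz,K_j)\le1\le2^{-b(h+\delta n-|K_j|)}$. Multiplying these bounds with \eqref{eq:w} and using $|K|=\ell+\sum_j|K_j|$, we obtain
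$$\guess(\Pz',K)\le2^{-b\,(E(h+\delta n)-|K|)}.\qedhere$$
\end{proof}

The gain $\delta$ depends only on $r$ and not on the size of the puzzle. This allows us to repeat the step until the hardness reaches $rn$.

\begin{prop}\label{prop:iterate}
Let $r\ge1$ be an integer and $R=r4^{r+2}$. There is an integer $n^*$ such that, for every sufficiently large multiple $n$ of $n^*$, there is an $(rn,R)$-hard puzzle of length $Rn$ and breadth at most $5n$.
\end{prop}
\begin{proof}
Take $b=R$, and let $\delta$ and $\gamma$ be as in Proposition \ref{prop:step}, so that $R\delta=r$. Fix an integer $n_0\ge R/\gamma$. In particular $n_0\ge2R$. For $i=0,\dots,R$ we construct a multiple $n_i$ of $n_0$ and an $(i\delta n_i,b)$-hard puzzle $\Pz_i$ of length $in_i$ with
$$\ov(\Pz_i)\le\frac{i}{n_0}\,n_i,\qquad \br(\Pz_i)\le\Big(4+\frac{2i}{n_0}\Big)n_i.$$
Let $\Pz_0$ have one candidate and no elements. For $i<R$ we have $i\delta n_i\le rn_i$ and $\ov(\Pz_i)\le\gamma n_i$, so Proposition \ref{prop:step} applies to $\Pz_i$ with $n=n_i$. For a sufficiently large $E$, let $\Pz_{i+1}$ be the resulting puzzle and put $n_{i+1}=En_i$. Its length and hardness are as required. The bounds on overlap and breadth follow from (a) and (b), because $E\le n_{i+1}/n_0$.

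The puzzle $\Pz_R$ is $(rn_R,R)$-hard, has length $Rn_R$ and has breadth at most $5n_R$. In the last step $E$ may be any sufficiently large integer, so we can take $n^*=n_{R-1}$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\subsection*{Proper versus improper sample compression schemes}

A class is \emph{intersection-closed} if the intersection of any two of its concepts is again a concept. Such classes are compressed by the closure algorithm \cite{HSW,FW}. Because we bounded the breadth of our puzzles and not only the VC-dimension, that algorithm applies to them.

\begin{cor}\label{cor:closed}
The class $\C$ in Theorem \ref{thm:main} can be chosen to be a subclass of an intersection-closed class $\C^\cap$ that has VC-dimension at most $d$ and a proper unlabeled scheme of size $d$. In particular, $\C$ has an improper unlabeled scheme of size $d$.
\end{cor}
\begin{proof}
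We have $\C=\C(\Pz)$ with $\br(\Pz)\le d$. Let $\C^\cap$ consist of the intersections of non-empty families of concepts of $\C$. Suppose that $\C^\cap$ shatters $Z$. Then some concept of $\C$ contains $Z$, and for each $u\in Z$ some concept of $\C$ contains $Z\setminus\{u\}$ but not $u$. So $Z$ is irredundant, and $\vc(\C^\cap)\le d$.

Let $s\in\RS(\C^\cap)$. Its positive elements form an intersecting set. Compress $s$ to a minimal subset $Z$ of them whose holes have the same intersection, where the empty intersection is $\Lambda$. By minimality $Z$ is irredundant, so $|Z|\le d$. Reconstruct the intersection of all concepts of $\C$ that contain $Z$. This is the smallest member of $\C^\cap$ that contains the positive elements of $s$, and hence it realizes $s$.
\end{proof}

Thus passing to a subclass can increase the size of an optimal proper scheme by an unbounded factor, although it never increases the size of an optimal improper one. It also follows that no general transformation turns improper schemes into proper ones at a constant-factor cost.

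We end with what the theorem leaves open. The groups of Lemma \ref{lem:group} are enormous and are used at every step, so the ratio between the size and the VC-dimension grows extremely slowly. A large gap remains between this and the upper bound $2^{O(d)}$ of \cite{Che}, and we do not know whether proper schemes of polynomial size always exist. Our argument also charges for side information as in Definition \ref{def:scheme}. It does not apply when the retained examples may be ordered for free, since their order can carry about $k\log k$ bits. Finally, by Corollary \ref{cor:closed}, a counterexample to the conjecture for improper schemes would need a different construction.

\end{document}
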